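\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newtheorem{defn}{Definition}[section]
\newtheorem{cond}{Condition}[section]
\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\K{\mathcal{K}}
\def\HH{\mathcal{H}}
\def\Sc{\mathcal{S}}
\def\DD{\mathcal{D}}
\def\G{\mathcal{G}}
\def\la{\langle}
\def\ra{\rangle}

\begin{document}
\title{Mean-field limit of the quantum Calogero system with singular kernel to the Calogero--Moser derivative NLS equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study $N$ bosons on the line with Calogero's inverse-square interaction at coupling $\beta/N$, without cutoff. For every $\beta>-1$ and every condensate wave function in $H^1$, we prove that condensation persists for all times and that the condensate solves the Calogero--Moser derivative nonlinear Schr\"odinger equation in its gauged form. The initial state may be a product, or any condensed state with bounded energy per particle. The range of $\beta$ covers the whole defocusing case and every focusing mass below that of the soliton. The proof combines Dunkl operators with a symmetrization method from the theory of stochastic vortices. Its central estimate controls the symmetrized singular term by conserved quantities, uniformly in $N$.
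\end{abstract}

\tableofcontents

\section{Introduction}
This paper derives the Calogero--Moser derivative nonlinear Schr\"odinger equation (CM-DNLS) from the dynamics of the quantum Calogero system.

For $N\geq3$ and $\beta\in\R$, put
$$
\lambda=\frac{\beta}{N},\qquad x_{jk}=x_j-x_k,\qquad W=\prod_{j<k}|x_{jk}|^{\lambda}.
$$
The Calogero system \cite{Cal} is the Schr\"odinger equation $i\partial_t\Psi=H_N\Psi$ for symmetric functions on $\R^N$, where
\begin{equation}\label{HN}
H_N=-\sum_{j=1}^N\partial_j^2+\sum_{j<k}\frac{2\lambda(\lambda-1)}{x_{jk}^2}
\end{equation}
acts on functions of the form $W\times$(a symmetric Schwartz function). The weight $W$ is locally square integrable exactly when $\beta>-1$. The quadratic form of $H_N$ is $\sum_j\|\partial_j\Psi-\lambda\sum_{k\ne j}\Psi/x_{jk}\|^2$.

Write $\K=\mathrm{p.v.}\frac1x$, $P=-i\partial_x$ and $\rho=|u|^2$. Replacing the sum over $k$ by its mean suggests the energy per particle
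\begin{equation}\label{energy}
\int|u'-\beta(\K*\rho)u|^2=\int|u'|^2+\pi\beta\int\rho\,|P|\rho+\frac{\pi^2\beta^2}{3}\int\rho^3,
\end{equation}
and hence the equation
\begin{equation}\label{CM}
i\partial_tu=-\partial_x^2u+2\pi\beta\big(|P|\,|u|^2\big)u+\pi^2\beta^2|u|^4u,\qquad \|u\|_{L^2}=1.
\end{equation}
The gauge transformation $z=u\exp(-i\pi\beta\int_{-\infty}^x|u|^2)$ turns (\ref{CM}) into
\begin{equation}\label{CM2}
i\partial_tz=-\partial_x^2z+2\pi\beta\big((P+|P|)|z|^2\big)z .
\end{equation}
Multiplying $z$ by $\sqrt{2\pi|\beta|}$ gives the usual CM-DNLS with mass $2\pi|\beta|$. It is defocusing for $\beta>0$ and focusing for $\beta<0$, and $\beta=-1$ corresponds to the mass of the soliton.

The defocusing equation goes back to Pelinovsky \cite{Pe}. G\'erard and Lenzmann \cite{GL} developed the theory of the focusing one. Killip, Laurens and Vi\c{s}an \cite{KLV} proved well-posedness in the critical Hardy space. Kim, Kim and Kwon \cite{KKK} constructed finite-time blow-up just above the soliton mass.

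The connection with particles has remained formal. Collective field theory for the quantum system \cite{AJL,Po95} predicts a functional that reduces to (\ref{energy}) when $\lambda=\beta/N$. Abanov, Bettelheim and Wiegmann \cite{ABW} obtained the equation from a formal continuum limit of the classical system. To our knowledge, CM-DNLS has not been rigorously derived from any particle system. We give such a derivation from (\ref{HN}).

\subsection{Weakly interacting Bose systems with singular kernel}
The mean-field limit for bosons was proved by Spohn \cite{Sp} for bounded potentials and by Erd\H{o}s and Yau \cite{EY} for the Coulomb potential. Knowles and Pickl \cite{KP} gave rates for a class of singular potentials. In one dimension, short-range and point interactions lead to the cubic equation \cite{AGT,AB}, and three-body interactions lead to the quintic one \cite{CP}. The closest results that we know concern almost-bosonic anyons, whose Hamiltonian is also a sum of squares involving a kernel of degree $-1$. A trial-state analysis is given in \cite{AGL}, and the dynamics of extended anyons are treated in \cite{GiL,GP}. In the plane, however, such a kernel is locally integrable.

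The interaction in (\ref{HN}) lies outside these theories. It is not form bounded by the kinetic energy, product states have infinite energy, and $1/x$ is not locally integrable. For independent particles, $N^{-1}\sum_k1/x_{1k}$ has Cauchy fluctuations of order one. Moreover, the limit contains a quintic term although (\ref{HN}) has only pair interactions.

Our treatment of the singularity comes from the work of Chen and Ge \cite{CG} on large deviations of stochastic vortices. They write the singular term in Delort's symmetrized form \cite{De}. They then bound its part near the diagonal by a small local mass times a quadratic quantity controlled by the dynamics, and absorb it. The two problems are related, because $-W^{-1}H_NW$ generates Brownian particles with the drift $2\lambda\sum_k1/x_{jk}$. In \cite{CG} the controlling quantity is the viscous dissipation. The unitary dynamics has no dissipation, and conserved Dunkl momenta will take its place.

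We also use known algebraic structures. Dunkl operators \cite{Du} entered the Calogero model in \cite{Po92}. Their relation to Lax operators with infinitely many variables appears in \cite{NS,SV}. The linear motion of the position operator underlies both the classical solution \cite{KKS} and the explicit formulas of \cite{Ge,KLV}.

\subsection{Notations and definitions}
We write $\|\cdot\|$ for $L^2$ norms, and inner products are antilinear in the first argument. For sequences of vectors, $A_N\approx B_N$ means $\|A_N-B_N\|\to0$. We often omit the index $N$. Let $S=\operatorname{sgn}P$, so that $\K*g=-i\pi Sg$, and let
$$\Sigma=\{f\in H^1(\R):xf\in L^2(\R)\}.$$

The operator $s_{jk}$ exchanges $x_j$ and $x_k$, and $s_{11}=1$. A sum $\sum_k$ without a range runs over $2\le k\le N$. Let $\HH_N\subset L^2(\R^N)$ be the space of symmetric functions, and $\HH'_N$ the space of functions symmetric in $X=(x_2,\dots,x_N)$. On $\HH_N'$ the operator $\Pi=\frac1N\sum_{k=1}^Ns_{1k}$ is the orthogonal projection onto $\HH_N$. We give $\Sc_N=W\Sc(\R^N)$ the topology of the Schwartz space.

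For a unit vector $u$, let $q^u_j$ be the projection $1-|u\ra\la u|$ acting on $x_j$. Unit vectors $\Psi_N\in\HH_N$ are \emph{condensed in $u$} if $\|q_1^u\Psi_N\|\to0$. Their $m$-particle density matrices, normalized to trace one, satisfy \cite[Section 2]{KP}
\begin{equation}\label{trace}
\operatorname{Tr}\big|\gamma^{(m)}_{\Psi_N}-|u\ra\la u|^{\otimes m}\big|\le\sqrt{8m}\,\|q_1^u\Psi_N\|.
\end{equation}

\subsection{Statement of the main result}
From now on $\beta>-1$. By Lemma \ref{lem_dyn} below, $H_N$ is essentially self-adjoint on $\Sc_N\cap\HH_N$, and we use the same letter for its closure.

For the limiting equation we use the theorem of de Moura and Pilod \cite{MP}: equation (\ref{CM2}) is locally well posed in $H^s(\R)$ for $s>1/2$. The existence time depends only on the norm of the datum, the solution depends continuously on the datum, and the solutions for different $s$ agree. We need $s=1,2$. The gauge transformation is a homeomorphism of these spaces which, like its inverse, preserves bounded sets. It therefore transfers the theorem to (\ref{CM}).

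\begin{lem}\label{lem_global}
For every $u_0\in H^1(\R)$ with $\|u_0\|=1$, the solution $u_t$ of (\ref{CM}) is global.
\end{lem}

We allow two kinds of initial states.
\begin{cond}\label{c1}
The unit vectors $\Psi_N\in\HH_N$ are condensed in $u_0$, belong to the form domain of $H_N$, and satisfy $\sup_NN^{-1}\la\Psi_N,H_N\Psi_N\ra<\infty$.
\end{cond}
\begin{cond}\label{c2}
$\Psi_N=u_0^{\otimes N}$.
\end{cond}

\begin{thm}[Mean-field limit]\label{main}
Let $\beta>-1$, let $u_0\in H^1(\R)$ with $\|u_0\|=1$, and let $u_t$ solve (\ref{CM}). Assume Condition \ref{c1} or Condition \ref{c2}, and put $\Psi_N(t)=e^{-itH_N}\Psi_N$. Then for every $T>0$ and $m\ge1$,
$$
\lim_{N\to\infty}\ \sup_{|t|\le T}\ \operatorname{Tr}\big|\gamma^{(m)}_{\Psi_N(t)}-|u_t\ra\la u_t|^{\otimes m}\big|=0 .
$$
\end{thm}

\begin{rem}
The energy per particle need not converge to (\ref{energy}). The function $u_t$ may have zeros, and no condition on its Fourier support is imposed. The proof gives no rate. It does not address $\beta\le-1$, where the domain above no longer lies in $L^2$, nor the classical limit of \cite{ABW}.
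\end{rem}

\subsection{Outline of proof}
We do not differentiate the density matrices in time. We describe condensation through an isometry from $L^2(\R)$ into $\HH_N'$ which asymptotically carries the position and the Lax operator of (\ref{CM}) to the position and the Dunkl momentum of the first particle. This property is transported by the two evolutions, because both move the position linearly.

The work lies in passing from condensation to such an isometry and back. In both directions we split the kernel at a small scale. The far part converges because it is continuous. In the near part we subtract the exchanged wave function, which produces a divided difference. We bound this by two Dunkl momenta, and its contribution is small because few particles lie in any short interval.

Section \ref{sec_proof} proves the theorem from a list of lemmas. Section \ref{sec_est} contains the estimates of the singular term. Section \ref{sec_lax} treats the limiting equation, and Section \ref{sec_emb} proves the two passages just described. The appendices construct the $N$-body dynamics and deal with product states.

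\section{Proof of the main theorem}\label{sec_proof}
\subsection{Dunkl operators and the Lax operator}
On $\Sc_N$ define $Q_j=W\partial_jW^{-1}$ and
\begin{equation}\label{Dunkl}
iD_j=Q_j+\lambda\sum_{k\ne j}\frac{1-s_{jk}}{x_{jk}}=\partial_j-\lambda\sum_{k\ne j}\frac{1}{x_{jk}}s_{jk}.
\end{equation}
These are the Dunkl operators conjugated by $W$. They are continuous on $\Sc_N$, they commute with one another for every $\lambda$, and $s_{jk}D_j=D_ks_{jk}$ \cite{Du,Ro}. Direct computation gives
\begin{equation}\label{comm}
i[D_j,x_j]=1+\lambda\sum_{k\ne j}s_{jk},\qquad i[D_j,x_k]=-\lambda s_{jk}\quad(k\ne j).
\end{equation}
On symmetric functions $\sum_jD_j^2$ equals (\ref{HN}) \cite{Po92}.

\begin{lem}\label{lem_dyn}
The space $\Sc_N$ is continuously and densely embedded in $L^2(\R^N)$, and each $D_j$ is symmetric on it. The operator $\sum_jD_j^2$ is essentially self-adjoint on $\Sc_N$, and its closure $H$ commutes with permutations. There is a dense subspace $\DD_N$ of $\Sc_N$, invariant under permutations, $x_j$, $D_j$ and $e^{-itH}$, on which
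\begin{equation}\label{Heis}
D_je^{-itH}=e^{-itH}D_j,\qquad x_je^{-itH}=e^{-itH}(x_j+2tD_j).
\end{equation}
\end{lem}

Thus $H_N$ is the restriction of $H$ to $\HH_N$, and $\la\Psi,H_N\Psi\ra=N\|D_1\Psi\|^2$ for $\Psi\in\Sc_N\cap\HH_N$.

For $u\in H^1(\R)$ the Lax operator is
\begin{equation}\label{Lax}
L_u=P+\pi\beta\,uS\bar u,\qquad\text{that is,}\qquad iL_uf=f'-\beta u\,\K*(\bar uf).
\end{equation}
It is a bounded perturbation of $P$, self-adjoint on $H^1(\R)$.

\begin{lem}\label{lem_lax}
Let $u_t$ be as in Theorem \ref{main}. For each $t$ there is a unitary operator $U$ on $L^2(\R)$ such that $U\Sigma=\Sigma$, $Uu_0=u_t$, and
\begin{equation}\label{Heis1}
L_{u_t}Uf=UL_{u_0}f,\qquad xUf=U(x+2tL_{u_0})f\qquad(f\in\Sigma).
\end{equation}
\end{lem}

\subsection{Adapted embeddings}
\begin{defn}\label{def}
Let $u\in H^1(\R)$ with $\|u\|=1$. A sequence of linear isometries $\iota=\iota_N:L^2(\R)\to\HH_N'$ is \emph{adapted to $u$} if the following hold.
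\begin{itemize}
\item[(A1)] $\Pi\iota f\approx\la u,f\ra\,\iota u$ for every $f\in L^2(\R)$.
\item[(A2)] For every $f\in\Sigma$ there are $\Xi_N\in\Sc_N\cap\HH_N'$ with
$$
\Xi_N\approx\iota f,\qquad x_1\Xi_N\approx\iota(xf),\qquad D_1\Xi_N\approx\iota L_uf,\qquad\sup_N\|D_2\Xi_N\|<\infty .
$$
\end{itemize}
\end{defn}

In the next three lemmas, $u\in H^1(\R)$ is a unit vector.

\begin{lem}\label{lem_in}
Let $\Psi_N\in\Sc_N\cap\HH_N$ be condensed in $u$, with $\sup_N\|D_1\Psi_N\|<\infty$. Then there is a sequence $\iota$ adapted to $u$ with $\iota u\approx\Psi_N$.
\end{lem}

\begin{lem}\label{lem_out}
Let $\iota$ be adapted to $u$, and let $\Psi_N\in\HH_N$ be unit vectors with $\iota u\approx\Psi_N$. Then $\Psi_N$ is condensed in $u$.
\end{lem}

\begin{lem}\label{lem_prod}
There are unit vectors $\Psi_N\in\Sc_N\cap\HH_N$ with $\Psi_N\approx u^{\otimes N}$ and $\sup_N\|D_1\Psi_N\|<\infty$.
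\end{lem}

\subsection{Propagation of condensation}
\begin{prop}\label{prop}
Let $\iota_0$ be adapted to $u_0$, let $t_N\to t$, and let $U$ be given by Lemma \ref{lem_lax} at time $t$. Then $\iota=e^{-it_NH}\iota_0U^*$ is adapted to $u_t$.
\end{prop}
\begin{proof}
Since $H$ commutes with permutations, $\iota$ maps into $\HH_N'$. Property (A1) follows from the same fact and $Uu_0=u_t$.

Let $f\in\Sigma$ and $g=U^*f\in\Sigma$. Choose $\Xi_N$ as in (A2) for $\iota_0$ and $g$. By density and symmetrization in $X$, we may take $\Xi_N\in\DD_N\cap\HH_N'$. Put $\Xi_N'=e^{-it_NH}\Xi_N$, so that $\Xi_N'\approx\iota f$. By (\ref{Heis}) and (\ref{Heis1}),
$$
D_1\Xi_N'\approx e^{-it_NH}\iota_0L_{u_0}g=\iota L_{u_t}f,\qquad
x_1\Xi_N'\approx e^{-it_NH}\iota_0(x+2tL_{u_0})g=\iota(xf).
$$
Finally $\|D_2\Xi_N'\|=\|D_2\Xi_N\|$ is bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The conclusion is unchanged if $\Psi_N$ is replaced by unit vectors $\Psi_N'\approx\Psi_N$ in $\HH_N$. So we may assume the hypotheses of Lemma \ref{lem_in}. Under Condition \ref{c1} this holds because $\Sc_N\cap\HH_N$ is a form core, and under Condition \ref{c2} it follows from Lemma \ref{lem_prod}.

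Let $\iota_0$ be given by Lemma \ref{lem_in} and let $t_N\to t$. The sequence $\iota$ of Proposition \ref{prop} is adapted to $u_t$, and $\iota u_t=e^{-it_NH}\iota_0u_0\approx\Psi_N(t_N)$. By Lemma \ref{lem_out}, $\Psi_N(t_N)$ is condensed in $u_t$. Since the convergent sequence $t_N$ is arbitrary and $t\mapsto u_t$ is continuous, (\ref{trace}) gives uniform convergence on $[-T,T]$.
\end{proof}

\section{A priori estimates and crucial inequalities}\label{sec_est}
\subsection{The symmetrized singular term}
For $\Xi\in\Sc_N\cap\HH_N'$ put
$$
Z_k=\frac{\Xi-s_{1k}\Xi}{x_{1k}}\in\Sc_N,\qquad 2\le k\le N.
$$
All the $Z_k$ have the same norm. The following inequality of Hardy type replaces the dissipation bound of \cite{CG}.

\begin{lem}\label{lem_hardy}
With $c_\beta=2/\min\{1,1+\beta\}$, we have $\|Z_2\|\le c_\beta(\|D_1\Xi\|+\|D_2\Xi\|)$.
\end{lem}
\begin{proof}
Let $Z=Z_2$ and $A=i(D_1-D_2)$. The operator $A$ is skew-symmetric, so (\ref{comm}) gives
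\begin{equation}\label{hardy1}
2\operatorname{Re}\la Z,A(x_{12}Z)\ra=\la Z,[A,x_{12}]Z\ra
=\Big\la Z,\Big(2+4\lambda s_{12}+\lambda\sum_{k\ge3}(s_{1k}+s_{2k})\Big)Z\Big\ra .
\end{equation}
If $\lambda\le0$, the right side is at least $(2+2N\lambda)\|Z\|^2=2(1+\beta)\|Z\|^2$.

Suppose $\lambda>0$. We have $s_{12}Z=Z$, and $Z$ is symmetric in $x_3,\dots,x_N$. For $j=1,2$, the vector $(N-1)^{-1}(1+\sum_{k\ge3}s_{jk})Z$ is therefore the orthogonal projection of $Z$ onto the functions symmetric in $x_j,x_3,\dots,x_N$. Hence $\la Z,\sum_{k\ge3}s_{jk}Z\ra\ge-\|Z\|^2$, and the right side of (\ref{hardy1}) is at least $2\|Z\|^2$.

Finally, $A(x_{12}Z)=A(1-s_{12})\Xi=(1+s_{12})A\Xi$. The left side of (\ref{hardy1}) is thus at most $4\|Z\|(\|D_1\Xi\|+\|D_2\Xi\|)$.
\end{proof}

Fix a smooth even function $0\le\psi\le1$, supported in $[-1,1]$ and equal to one near $0$. For $\ell>0$ define
$$
\psi_\ell(x)=\psi(x/\ell),\qquad\K_\ell(x)=\frac{1-\psi_\ell(x)}{x},\qquad h_\ell(x)=-\int_{|x|}^\infty\psi_\ell(y)\frac{dy}{y}.
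$$
The function $\log|x|-h_\ell(x)$ is smooth, with derivative $\K_\ell$. Since $0\le-h_\ell(x)\le\log_+(\ell/|x|)$,
\begin{equation}\label{hexp}
\int\big(e^{\theta|h_\ell|}-1\big)\,dx\le\frac{2\ell}{1-\theta}\qquad(0\le\theta<1).
\end{equation}
The Fourier transforms of $\K_\ell$ are uniformly bounded and converge pointwise to that of $\K$ as $\ell\to0$. Consequently
\begin{equation}\label{conv}
\K_\ell*g\to\K*g\ \text{ in }L^2\text{ if }g\in L^2,\qquad\text{and in }L^\infty\text{ if }g\in H^1,
\end{equation}
and $\|\K_\ell*g\|_\infty\le C\|g\|_{H^1}$.

The short-range correlations of the first particle are described by
$$
\omega_\ell(y)=\omega_\ell(y;X)=\exp\Big(\lambda\sum_kh_\ell(y-x_k)\Big).
$$
For any $\ell,r>0$, formula (\ref{Dunkl}) can be rewritten as
\begin{equation}\label{split}
iD_1\Xi=\omega_\ell\,\partial_1(\omega_\ell^{-1}\Xi)+\lambda\sum_k(\K_r-\K_\ell)(x_{1k})\,\Xi
-\lambda\sum_k\K_r(x_{1k})s_{1k}\Xi+\lambda\sum_k\psi_r(x_{1k})Z_k ,
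\end{equation}
with $\omega_\ell$ evaluated at $y=x_1$. Indeed, the first two terms add up to $\partial_1\Xi-\lambda\sum_k\psi_r(x_{1k})\Xi/x_{1k}$. Note that $\omega_\ell^{-1}\Xi$ is smooth in $x_1$ for almost every $X$.

\subsection{Convolution estimates}
\begin{lem}\label{lem_conv}
Let $\iota:L^2(\R)\to\HH_N'$ be isometries, let $u\in H^1(\R)$ be a unit vector, and put $\rho=|u|^2$.

{\rm(1)} Property {\rm(A2)} implies
\begin{equation}\label{mult}
\phi(x_1)\,\iota f\approx\iota(\phi f)\qquad(\phi\in C_b(\R),\ f\in L^2).
\end{equation}

{\rm(2)} Assume {\rm(A1)} and (\ref{mult}). For $\kappa\in C_0(\R)$ and $f\in L^2$,
\begin{equation}\label{exch}
\frac1N\sum_k\kappa(x_{1k})s_{1k}\,\iota f\approx\iota\big(u\;\kappa*(\bar uf)\big).
\end{equation}
If moreover $\Psi_N\in\HH_N$ and $\Psi_N\approx\iota u$, then
\begin{equation}\label{lln}
\frac1N\sum_k\phi(x_k)\Psi_N\approx\Big(\int\phi\rho\Big)\Psi_N\qquad(\phi\in C_b(\R)).
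\end{equation}
\end{lem}
\begin{proof}
(1) Let $g\in\Sigma$ and apply (A2) to $f=(x\pm i)^{-1}g$. We get $(x_1\pm i)\Xi_N\approx\iota g$, and so $(x_1\pm i)^{-1}\iota g\approx\Xi_N\approx\iota f$. By density, (\ref{mult}) holds for $\phi=(x\pm i)^{-1}$ and all vectors in $L^2$. The functions $\phi$ with this property form a uniformly closed algebra, which therefore contains $C_0(\R)$.

Now let $\phi\in C_b$ and let $f$ have compact support. Choose $\chi\in C_c$ with $\chi f=f$. Then $\phi(x_1)\iota f\approx(\phi\chi)(x_1)\iota f\approx\iota(\phi f)$, and density completes the proof.

(2) For $p\in\R$, (A1) and (\ref{mult}) give
$$
\frac1N\sum_{k=1}^Ne^{ipx_{1k}}s_{1k}\,\iota f=e^{ipx_1}\Pi e^{-ipx_1}\iota f\approx\la u,e^{-ipx}f\ra\,\iota(e^{ipx}u).
$$
The term $k=1$ is $O(1/N)$. Fourier inversion and dominated convergence yield (\ref{exch}) for Schwartz $\kappa$. Both sides have norm at most $\|\kappa\|_\infty\|f\|$, so (\ref{exch}) extends to $C_0$. Lastly,
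$$\frac1N\sum_{k=1}^N\phi(x_k)\Psi_N=\Pi\phi(x_1)\Psi_N\approx\Pi\iota(\phi u)\approx\la u,\phi u\ra\Psi_N.\qedhere$$
\end{proof}

\subsection{Absence of concentration}
\begin{lem}\label{lem_good}
Let $\rho$ be a bounded probability density, and let the unit vectors $\Psi_N\in\HH_N$ satisfy (\ref{lln}). Fix
$$
I=[-R,R],\qquad0<\delta\le\frac1{8(1+|\beta|)},\qquad r=\frac{\delta}{32(1+\|\rho\|_\infty)} .
$$
There are sets $\G_N\subset\R^{N-1}$ and smooth symmetric functions $0\le\zeta_N(X)\le1$, supported in $\G_N$ and with bounded derivatives, such that:
\begin{itemize}
\item[\rm(1)] $\zeta_N\Psi_N\approx\Psi_N$ and $|\partial_k\zeta_N|\le C/N$;
\item[\rm(2)] if $X\in\G_N$ and $y\in I$, at most $\delta N$ coordinates of $X$ lie within $2r$ of $y$;
\item[\rm(3)] if $X\in\G_N$ and $\ell\le r$, then $\|\omega_\ell^{\pm1}-1\|_{L^4(I)}\le C\ell^{1/4}$.
\end{itemize}
The constant $C$ does not depend on $N$, $X$ or $\ell$.
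\end{lem}
\begin{proof}
Let $\mathcal A=r\mathbb Z\cap[-R-1,R+1]$. Define $\G_N$ by requiring that, for each $a\in\mathcal A$, at most $\delta N$ coordinates lie within $3r$ of $a$. This gives (2).

Choose a smooth $\phi$ with $1_{[-3,3]}\le\phi\le1_{[-4,4]}$. Choose a smooth $0\le\chi\le1$ equal to one on $(-\infty,\delta/2]$ and supported in $(-\infty,\delta)$. Put
$$
\zeta_N=\prod_{a\in\mathcal A}\chi\Big(\frac1N\sum_k\phi\Big(\frac{x_k-a}{r}\Big)\Big).
$$
Since $\int\phi((x-a)/r)\rho(x)\,dx\le\delta/4$, (1) follows from (\ref{lln}) and Chebyshev's inequality.

For (3), fix $a\in\mathcal A$. When $|y-a|\le r$, only the $n\le\delta N$ coordinates within $3r$ of $a$ contribute to $\omega_\ell(y)$, and we may assume $n\geq1$. As $4|\lambda|n\le1/2$, convexity gives
$$
|\omega_\ell(y)^{\pm1}-1|^4\le e^{4|\log\omega_\ell(y)|}-1\le\frac1n\sum_{k:\,|x_k-a|\le3r}\big(e^{|h_\ell(y-x_k)|/2}-1\big).
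$$
Integrate using (\ref{hexp}) and sum over $a$.
\end{proof}

\section{Regularity of the limiting trajectories}\label{sec_lax}
This section proves Lemmas \ref{lem_global} and \ref{lem_lax}. The Lax pair is that of \cite{GL}, in the gauge used in \cite{KKK}. We include the computation because we need both signs of $\beta$ and data with arbitrary Fourier support.

\subsection{Lax pair for $H^2$ solutions}
Put $c=\pi\beta$ and $B_u=P^2+2c\,u|P|\bar u+c^2\rho^2$, so that (\ref{CM}) reads $i\partial_tu=B_uu$. Expanding $L_u^2$, we find
$$
C_u:=B_u-L_u^2=ic\,(u'S\bar u-uS\bar u')+c^2(\rho^2-uS\rho S\bar u).
$$
For $u\in H^2$ this operator is symmetric and is bounded on $L^2$ and on $H^1$, with continuous dependence on $u$. We claim that, as maps from $H^1$ to $L^2$,
\begin{equation}\label{laxid}
[C_u,L_u]=c\,\big(vS\bar u-uS\bar v\big),\qquad v=B_uu .
\end{equation}
By continuity we may take $u$ Schwartz, and then $[C_u,L_u]=[B_u,L_u]$. We compare powers of $c$. The coefficient of $c$ in $[B_u,L_u]$ is
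$$
[P^2,uS\bar u]+2[u|P|\bar u,P]=-u''S\bar u+uS\bar u''.
$$
With the function $g=-i\rho'$, the coefficient of $c^2$ is
$$
2[u|P|\bar u,uS\bar u]+[\rho^2,P]=2u(SgS-g)\bar u=2u\,[(Sg),S]\,\bar u .
$$
Here $(Sg)$ denotes multiplication by the function $|P|\rho$. The last equality is Cotlar's identity, which follows from $\operatorname{sgn}(\xi+\eta)(\operatorname{sgn}\xi+\operatorname{sgn}\eta)=1+\operatorname{sgn}\xi\operatorname{sgn}\eta$. The coefficient of $c^3$ is $u[\rho^2,S]\bar u$. The three terms add up to the right side of (\ref{laxid}).

Let $u_t$ be an $H^2$ solution on an interval containing $0$, and abbreviate $L_t=L_{u_t}$, and similarly $B_t$, $C_t$. By (\ref{laxid}), $i\partial_tL_t=[C_t,L_t]$. Solve $i\partial_tV_t=C_tV_t$ with $V_0=1$. Then $V_t$ is unitary on $L^2$ and is an isomorphism of $H^1$. For $f\in H^1$ the derivative of $V_t^*L_tV_tf$ vanishes, so $L_tV_t=V_tL_0$.

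Put $U_t=V_te^{-itL_0^2}$. The domain of $L_t^2$ is $H^2$, so
$$L_tU_t=U_tL_0,\qquad i\partial_tU_tf=B_tU_tf\quad(f\in H^2).$$
Since $B_t$ is symmetric, $\la U_tf,u_t\ra$ is constant. Therefore $u_t=U_tu_0$, and the norms $\|L_t^ju_t\|$, $j=0,1,2$, are conserved.

To treat the position, let $\phi_p(x)=(e^{ipx}-1)/(ip)$ with $0<p\le1$. Then
$$
i[B_t,\phi_p]=e^{ipx}\Big(2P+p+2c\,u_t\frac{|P+p|-|P|}{p}\bar u_t\Big).
$$
These operators are bounded from $H^1$ to $L^2$, uniformly in $p$ and locally uniformly in $t$. They converge strongly to $2L_t$ as $p\to0$. For $f\in H^2$, and by density for $f\in H^1$,
$$
U_t^*\phi_pU_tf-\phi_pf=\int_0^tU_s^*\,i[B_s,\phi_p]\,U_sf\,ds\ \longrightarrow\ 2tL_0f .
$$
For $g\in L^2$, the family $\phi_pg$ is bounded in $L^2$ if and only if $xg\in L^2$, and in that case it converges to $xg$. Hence $U_t\Sigma=\Sigma$ and (\ref{Heis1}) holds.

\subsection{Proof of Lemmas \ref{lem_global} and \ref{lem_lax}}
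\begin{proof}[Proof of Lemma \ref{lem_global}]
We first show, by a compactness argument of the kind used in \cite{GL}, that
\begin{equation}\label{coer}
\|u'\|\le C_\beta\|L_uu\|\qquad(u\in H^1,\ \|u\|=1).
\end{equation}
If this fails, scaling gives $u_n$ with $\|u_n\|=\|u_n'\|=1$ and $\|L_{u_n}u_n\|\to0$. Since $\|(\K*|u_n|^2)u_n\|\le\pi\|u_n\|_\infty^2$, the norms $\|u_n\|_\infty$ are bounded below. After translations, a subsequence converges weakly in $H^1$ and locally uniformly to some $v\ne0$.

The density $\sigma=|v|^2$ has mass $M\in(0,1]$, and $v'=\beta(\K*\sigma)v$. Thus $\sigma'=2\beta\sigma\,\K*\sigma$. Symmetrization gives, for $\phi\in C_c^\infty$,
$$
-\int\phi'\sigma=\beta\iint\frac{\phi(x)-\phi(y)}{x-y}\,\sigma(x)\sigma(y)\,dx\,dy .
$$
Take $\phi=x\psi(x/R)$ and let $R\to\infty$. We obtain $1+\beta M=0$, which is impossible for $\beta>-1$. This proves (\ref{coer}).

For $H^2$ solutions, (\ref{coer}) and conservation of $\|L_tu_t\|$ bound the $H^1$ norm in terms of $\|u_0\|_{H^1}$. The operator $uS\bar u$ is bounded on $L^2$ and $H^1$ by $C\|u\|_{H^1}^2$, so conservation of $\|L_t^2u_t\|$ then bounds the $H^2$ norm. These solutions are therefore global.

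Given $u_0\in H^1$, take normalized $u_0^n\in H^2$ converging to $u_0$ in $H^1$. By continuous dependence, $u_t$ inherits the uniform $H^1$ bound of $u_t^n$. It is thus global, and $u_t^n\to u_t$ in $H^1$ for every $t$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem_lax}]
Let $U^n$ be the unitary operator constructed above for $u^n$ at time $t$. By (\ref{Heis1}), $U^n$ and $(U^n)^*$ are bounded on $\Sigma$ uniformly in $n$. The space $\Sigma$ is separable, dense in $L^2$ and compactly embedded in it. Along a subsequence, both families therefore converge strongly, to a unitary $U$ and its adjoint. Both limits preserve $\Sigma$, and $Uu_0=u_t$. For $s=0$ and $s=t$, the difference $L_{u_s^n}-L_{u_s}$ tends to zero in operator norm. Since $x$ and $L_{u_t}$ are closed, (\ref{Heis1}) passes to the limit.
\end{proof}

\section{Condensates and adapted embeddings}\label{sec_emb}
\subsection{Proof of Lemma \ref{lem_in}}
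\begin{proof}
Write $\Psi=\Psi_N$, $\rho=|u|^2$ and $E=\sup_N\|D_1\Psi_N\|$.

\emph{Step 1. The embedding.} For large $N$, let $\Theta(X)$ be the normalization of $\int\bar u(y)\Psi(y,X)\,dy$, and put $\iota f=f\otimes\Theta$. Then $\iota u\approx\Psi$, $\|q_2^u\Theta\|\to0$, and (\ref{mult}) holds exactly. We have $\Pi\iota u\approx\Psi\approx\iota u$. For $f\perp u$,
$$
\|\Pi\iota f\|^2=\frac{\|f\|^2}{N}+\frac{N-1}{N}\Big\|\int\bar f(x_2)\Theta\,dx_2\Big\|^2\le\|f\|^2\Big(\frac1N+\|q_2^u\Theta\|^2\Big)\to0 .
$$
This proves (A1). In particular (\ref{exch}) and (\ref{lln}) hold.

\emph{Step 2. Approximating vectors.} Fix $w\in C_c^\infty$ with $\la w,u\ra=1$. Let $f\in C_c^\infty$, and let $I=[-R,R]$ contain the supports of $f$ and $w$. For small $\delta$ take $r,\G_N,\zeta_N$ from Lemma \ref{lem_good}, and let $\ell\le r$. We shall send $N\to\infty$, then $\ell\to0$, then $\delta\to0$. Constants $C_\delta$ may depend on $\delta,f,w,u$, but not on $\ell$ or $N$.

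For $g\in C_c^\infty$ supported in $I$, define
$$
(M_g\Psi)(x_1,X)=\zeta_N(X)\,g(x_1)\,\omega_\ell(x_1)\int\bar w(y)\,\omega_\ell(y)^{-1}\Psi(y,X)\,dy,\qquad\Xi=M_f\Psi .
$$
For each $X$, this is an operator of rank at most one in the first variable. By Lemma \ref{lem_good}(3), for $g\in\{f,f',xf\}$ it differs from $\zeta_N|g\ra\la w|$ by at most $C_\delta\ell^{1/4}$ in norm. Hence
\begin{equation}\label{Mg}
\limsup_N\|M_g\Psi-\iota g\|\le C_\delta\ell^{1/4},\qquad g\in\{f,f',xf\}.
\end{equation}
Also $x_1\Xi=M_{xf}\Psi$ and $\omega_\ell\partial_1(\omega_\ell^{-1}\Xi)=M_{f'}\Psi$.

Let $\Lambda(y)=\lambda\sum_k(\log|y-x_k|-h_\ell(y-x_k))$. This function is smooth in $(y,X)$, and
$$
W^{-1}\Xi=\zeta_Nf(x_1)\int\bar w(y)\,e^{\Lambda(y)-\Lambda(x_1)}\,(W^{-1}\Psi)(y,X)\,dy .
$$
It follows that $\Xi\in\Sc_N\cap\HH_N'$. Differentiate this formula in $x_2$. The derivatives of $\zeta_N$ and $\Lambda$ are $O(1/N)$ for fixed $\ell$ and $\delta$, so $Q_2\Xi\approx M_fQ_2\Psi$. Since $Q_2\Psi=iD_2\Psi$ has norm at most $E$,
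\begin{equation}\label{Q2}
\limsup_N\|Q_2\Xi\|\le\big(\|f\|\|w\|+C_\delta\ell^{1/4}\big)E .
\end{equation}

\emph{Step 3. The regular part.} Let $Y$ be the sum of the first three terms on the right of (\ref{split}). The function $\kappa=\K_r-\K_\ell$ is bounded and Lipschitz. Applying (\ref{lln}) on finite nets in $I$, we see that
$$
\eta_N(X)=\sup_{y\in I}\Big|\frac1N\sum_k\kappa(y-x_k)-\kappa*\rho(y)\Big|
$$
satisfies $\|\eta_N\Psi\|\to0$. Multiplication by $\eta_N$ commutes with $M_f$, so the second term of (\ref{split}) is $\approx\beta(\kappa*\rho)(x_1)\Xi$. Here $\|\kappa*\rho\|_\infty$ is bounded uniformly in $r$ and $\ell$. In the third term, the operator acting on $\Xi$ has norm at most $|\beta|\|\K_r\|_\infty\le C_\delta$. Thus (\ref{Mg}) and (\ref{exch}) give
$$
\limsup_N\Big\|Y-\iota\Big(f'+\beta\big((\K_r-\K_\ell)*\rho\big)f-\beta u\,\K_r*(\bar uf)\Big)\Big\|\le C_\delta\ell^{1/4}.
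$$
By (\ref{conv}) and (\ref{Lax}), and since $r\to0$ with $\delta$,
\begin{equation}\label{Y}
\lim_{\delta\to0}\limsup_{\ell\to0}\limsup_{N\to\infty}\|Y-i\,\iota L_uf\|=0 .
\end{equation}

\emph{Step 4. Absorption of the singular part.} We claim that at almost every point, at most $\delta N$ of the terms $\psi_r(x_{1k})Z_k$ are nonzero. Suppose the term with index $k$ is nonzero. Then $\Xi\neq0$ or $s_{1k}\Xi\ne0$ at that point. In the first case $x_1\in I$ and $X\in\G_N$, and Lemma \ref{lem_good}(2) applies. In the second case $x_k\in I$, and the remaining coordinates form an element of $\G_N$. The coordinate $x_1$, and every $x_j$ with $j\ne1,k$ and $|x_{1j}|<r$, lies within $2r$ of $x_k$. Lemma \ref{lem_good}(2) again gives the claim.

By the Cauchy--Schwarz inequality and (\ref{split}),
\begin{equation}\label{small}
\|iD_1\Xi-Y\|=\Big\|\lambda\sum_k\psi_r(x_{1k})Z_k\Big\|\le|\beta|\sqrt\delta\,\|Z_2\| .
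\end{equation}
Moreover $iD_2\Xi=Q_2\Xi-\lambda Z_2$, because $\Xi$ is symmetric in $X$. Lemma \ref{lem_hardy} now yields
$$
\|Z_2\|\le c_\beta\big(\|Y\|+\|Q_2\Xi\|\big)+c_\beta\big(|\beta|\sqrt\delta+|\lambda|\big)\|Z_2\| .
$$
For small $\delta$ and large $N$ the last term can be absorbed, which gives $\|Z_2\|\le2c_\beta(\|Y\|+\|Q_2\Xi\|)$.

Combine this bound with (\ref{Mg})--(\ref{small}). For every $\varepsilon>0$ we can choose $\delta$, and then $\ell$, so that
$$
\limsup_N\big(\|\Xi-\iota f\|+\|x_1\Xi-\iota(xf)\|+\|D_1\Xi-\iota L_uf\|\big)\le\varepsilon,\qquad
\limsup_N\|D_2\Xi\|\le\|f\|\|w\|E+\varepsilon .
$$
The space $C_c^\infty$ is dense in $\Sigma$, and $L_u:\Sigma\to L^2$ is bounded. So for every $f\in\Sigma$ and $\varepsilon>0$ there is a sequence satisfying these two bounds. A diagonal choice proves (A2).
\end{proof}

\subsection{Proof of Lemma \ref{lem_out}}
\begin{proof}
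All the conclusions of Lemma \ref{lem_conv} hold. Given $\varepsilon>0$, choose $w\in C_c(\R)$ with $\|w\|=1$ and $\|w-u\|\le\varepsilon$, and let $I=[-R,R]$ contain its support. Choose $f\in C_c^\infty$ equal to one near $I$, and take $\Xi=\Xi_N$ from (A2) for this $f$. By Lemma \ref{lem_hardy}, $\sup_N\|Z_2\|<\infty$. Fix one admissible $\delta$, and take $r$ and $\G=\G_N$ from Lemma \ref{lem_good}. Constants below do not depend on $N$ or on the small parameter $\ell\le r$.

We shall show that $\Xi$ is almost independent of $x_1$ on $I\times\G$. Using (\ref{split}) with both scales equal to $\ell$, we get
\begin{equation}\label{ode}
\omega_\ell\,\partial_1(\omega_\ell^{-1}\Xi)=Y-\lambda\sum_k\psi_\ell(x_{1k})Z_k,\qquad
Y:=iD_1\Xi+\lambda\sum_k\K_\ell(x_{1k})s_{1k}\Xi .
\end{equation}
By (A2) and (\ref{exch}), $Y\approx\iota\big(f'+\beta u\,(\K_\ell-\K)*(\bar uf)\big)$. Apply (\ref{mult}) with a continuous cutoff that equals one on $I$ and vanishes on the support of $f'$. With (\ref{conv}) this gives
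\begin{equation}\label{Y2}
\limsup_N\|1_I(x_1)Y\|\le|\beta|\,\|u\|_\infty\|(\K_\ell-\K)*(\bar uf)\|\longrightarrow0\qquad(\ell\to0).
\end{equation}

For almost every $X\in\G$, let $O(X)$ be the oscillation of the smooth function $\omega_\ell^{-1}\Xi(\cdot,X)$ on $I$. Integrating (\ref{ode}) and using H\"older's inequality,
$$
O(X)\le\|\omega_\ell^{-1}\|_{L^2(I)}\|Y(\cdot,X)\|_{L^2(I)}+|\lambda|\sum_k(2\ell)^{1/4}\|\omega_\ell^{-1}\|_{L^4(I)}\|Z_k(\cdot,X)\|_{L^2(I)} .
$$
By Lemma \ref{lem_good}(3),
$$\|O\|_{L^2(\G)}\le C\big(\|1_I(x_1)Y\|+\ell^{1/4}\|Z_2\|\big).$$

Let $\Theta(X)\omega_\ell$ be the orthogonal projection of $\Xi(\cdot,X)$ onto $\omega_\ell$ in $L^2(I)$. For small $\ell$,
$$
\|\Xi(\cdot,X)-\Theta(X)\omega_\ell\|_{L^2(I)}\le\|\omega_\ell\|_{L^2(I)}\,O(X),\qquad|\Theta(X)|\le C\|\Xi(\cdot,X)\|_{L^2(I)} .
$$
Since $\|\omega_\ell-1\|_{L^2(I)}\le C\ell^{1/4}$, these bounds and (\ref{Y2}) imply
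\begin{equation}\label{flat}
\lim_{\ell\to0}\limsup_{N\to\infty}\|\Xi-\Theta\|_{L^2(I\times\G)}=0 .
\end{equation}

By (\ref{mult}), $w(x_1)\Xi\approx\iota(wf)=\iota w$, and so $\limsup_N\|w(x_1)\Xi-\Psi_N\|\le\varepsilon$. The projection $q_1^w$ commutes with $1_\G(X)$ and annihilates $w(x_1)\Theta(X)$. Therefore
$$
\|q_1^w\Psi_N\|\le\|1_{\G^c}\Psi_N\|+\|\Psi_N-w(x_1)\Xi\|+\|w\|_\infty\|\Xi-\Theta\|_{L^2(I\times\G)} .
$$
The first term tends to zero by Lemma \ref{lem_good}(1). By (\ref{flat}), $\limsup_N\|q_1^w\Psi_N\|\le\varepsilon$. Since $\|q_1^w-q_1^u\|\le2\varepsilon$ and $\varepsilon$ is arbitrary, $\Psi_N$ is condensed in $u$.
\end{proof}

\appendix
\section{The Calogero dynamics}
\begin{proof}[Proof of Lemma \ref{lem_dyn}]
For $\beta\ge0$ the weight $W^2$ grows polynomially. For $-1<\beta<0$, the arithmetic--geometric mean inequality gives $W^2\le\frac1N\sum_j\prod_{k\ne j}|x_{jk}|^\beta$, which is uniformly locally integrable. In both cases $\Sc_N$ embeds continuously and densely in $L^2$.

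Let $T_j=W^{-1}(iD_j)W$. For $\lambda\ge0$ and Schwartz functions $\Phi_1,\Phi_2$ one has \cite{Ro}
$$\int\big((T_j\Phi_1)\Phi_2+\Phi_1T_j\Phi_2\big)W^2dx=0.$$
The integral is holomorphic in $\operatorname{Re}\lambda>-1/N$, so it vanishes there too. Thus $D_j$ is symmetric.

Put $H^0=\sum_jD_j^2$. From (\ref{comm}) and $s_{jk}D_j=D_ks_{jk}$ we get $i[H^0,x_j]=2D_j$. Hence, if $\Psi_t$ solves $i\partial_t\Psi_t=H^0\Psi_t$ in $\Sc_N$, then so do $D_j\Psi_t$, $(x_j-2tD_j)\Psi_t$ and $s_{jk}\Psi_t$. For $\operatorname{Re}a>0$, one solution is
$$
(1+2iat)^{-d/2}\,W\exp\Big(-\frac{a|x|^2}{2(1+2iat)}\Big),\qquad d=N+\lambda N(N-1).
$$

Let $\DD_N$ be the span of the functions $We^{-a|x|^2/2}$ times polynomials, with $\operatorname{Re}a>0$. It is invariant under $x_j$, $D_j$ and permutations. It is dense in $\Sc_N$, since Hermite functions span a dense subspace of the Schwartz space. By induction on the degree, each element of $\DD_N$ is the initial value of a solution that stays in $\DD_N$.

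Solutions conserve the $L^2$ norm because $H^0$ is symmetric, so they are unique. They define a strongly continuous unitary group, which commutes with permutations, preserves $\DD_N$ and satisfies (\ref{Heis}). A dense invariant subspace on which the group is differentiable is a core for its generator \cite[Theorem VIII.10]{RS}. Thus $H^0$ is essentially self-adjoint on $\DD_N$, and hence on $\Sc_N$.
\end{proof}

\section{Product states}
\begin{proof}[Proof of Lemma \ref{lem_prod}]
We insert a short-range Jastrow factor. Choose $v=v_N\in C_c^\infty$ with $\|v\|=1$ and $\|v-u\|_{H^1}\le N^{-2}$. Then $v^{\otimes N}\approx u^{\otimes N}$, and $|v|^2$ is bounded in $H^1\cap L^\infty$. Put $b=1/N$ and
$$J=\exp\Big(\lambda\sum_{j<k}h_b(x_{jk})\Big).$$
Since $W^{-1}J$ is smooth, $Jv^{\otimes N}\in\Sc_N\cap\HH_N$. Let $\E$ denote expectation for independent $x_j$ with density $|v|^2$.

We claim that $\E[J^p\mid x_1]\le C$ for some $p>2$, uniformly in $x_1$ and $N$. If $\beta\ge0$, then $J\le1$. If $\beta<0$, choose $p>2$ with $\theta=p|\beta|/2<1$. By convexity,
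$$
J^p\le\frac1N\sum_{j=1}^N\prod_{k\ne j}e^{\theta|h_b(x_{jk})|}.
$$
In the $j$th term, integrate first over $x_k$ for $k\ne1,j$, and then over $x_j$ if $j\ne1$. By (\ref{hexp}), the result is at most $(1+Cb)^{N-1}\le C$.

Next, $\E|h_b(x_{12})|+\E h_b(x_{12})^2\le Cb$ and $\E|h_b(x_{12})h_b(x_{13})|\le Cb^2$. So $\mu_N=\E\log J$ is bounded, and
$$\operatorname{Var}(\log J)\le C\lambda^2(N^2b+N^3b^2)\le C/N.$$
Together with the $L^p$ bound, this gives $\E|e^{-\mu_N}J-1|^2\to0$. Thus $e^{-\mu_N}Jv^{\otimes N}\approx u^{\otimes N}$.

It remains to bound the energy. By symmetry,
$$
iD_1(Jv^{\otimes N})=J\,\big(v'(x_1)-Fv(x_1)\big)\prod_kv(x_k),\qquad F=\lambda\sum_k\K_b(x_{1k}).
$$
Given $x_1$, the summands of $F$ are independent and bounded by $C|\lambda|/b\le C$. Their variances add up to at most $CN\lambda^2/b\le C$. The conditional mean of $F$ is $\lambda(N-1)\K_b*|v|^2(x_1)$, which is bounded. By Bernstein's inequality, every conditional moment of $F$ is bounded uniformly in $x_1$ and $N$. H\"older's inequality now gives $\|D_1(Jv^{\otimes N})\|\le C\|v\|_{H^1}$. The normalization of $Jv^{\otimes N}$ is the required vector.
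\end{proof}

\end{document}
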